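\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title[Nonlinear Panels with Interactive Effects of Arbitrary Strength]{Root-$NT$ Estimation of Nonlinear Panel Data Models with Interactive Effects of Arbitrary Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study logit, probit, Poisson and other single-index panel data models whose index contains an approximately low-rank matrix of unobserved effects. The available inference theory for these models assumes strong factors and dimensions $N$ and $T$ of the same order. We construct an estimator of the slope which converges at the optimal rate $1/\sqrt{NT}$ whatever the strength of the factors, provided each dimension is at most a power of the other. The same rate is obtained for average partial effects. The estimator is asymptotically normal and correctly centered when the nonzero singular values of the low-rank component diverge faster than $(NT)^{1/4}$. This order cannot be lowered, even with a randomly assigned regressor. The loadings and factors are assumed to be spread over the panel, only an upper bound on their number is used, and only the conditional mean is specified. The procedure consists of convex programs and singular value decompositions. It rests on an iteration which turns the nonlinear model into a linear one, up to a bias of order $1/\sqrt{NT}$.
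\end{abstract}

\maketitle

\section{Introduction}
Repeated observation of the same units makes it possible to control for unobserved effects which are correlated with the regressors, and a factor structure is a flexible way to describe such effects. Many outcomes of interest are binary variables or counts. We therefore consider the model
\begin{equation}\label{model}
Y_{it}=F(\eta_{it})+E_{it},\qquad \eta_{it}=\sum_{k=1}^K\beta_kX_{kit}+\Gamma^l_{it}+\Gamma^d_{it},\qquad \E[E_{it}]=0,
\end{equation}
for $i=1,\dots,N$ and $t=1,\dots,T$. The link $F$ is known and $\beta\in\R^K$ is the parameter of interest. The unobserved matrix $\Gamma^l$ has rank $r$, so that $\Gamma^l_{it}=\lambda_i^\top f_t$ for $r$ loadings and factors, and $\Gamma^d$ is a small remainder. The logistic and normal distribution functions give the logit and probit models, and the exponential gives the Poisson and gravity models. We condition on the regressors and the effects. After exchanging the indices if necessary, $T\le N$. The factors are called strong when the nonzero singular values of $\Gamma^l$ are of order $\sqrt{NT}$, and weak when some are much smaller (see \cite{onatski}).

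When $F$ is the identity, the least-squares estimator of \cite{bai} solves a nonconvex problem and its distribution theory uses strong factors. Moon and Weidner \cite{mw} and Beyhum and Gautier \cite{bg} turn to convex programs involving the nuclear norm. The square-root estimator of \cite{bg} allows for $\Gamma^d\ne0$, an unknown rank and weak factors. Its rate is $1/\sqrt T$ for general regressors, and a second stage is asymptotically normal when the singular values are large enough. Faster rates under weak factors were obtained later. Zhu \cite{zhu} attains $1/\sqrt{NT}$ in a homoskedastic Gaussian model and shows that robustness has a cost for confidence intervals. Armstrong, Weidner and Zeleneev \cite{awz} attain $1/T$ with general errors. All these results on weak factors are for the linear model.

For nonlinear links, Chen, Fern\'andez-Val and Weidner \cite{cfw} derive the limit distribution and the incidental parameter bias of the maximum likelihood estimator when the factors are strong, their number is known, and $N/T$ has a finite positive limit. Zeleneev and Zhang \cite{zz} compute an equivalent estimator from a nuclear norm penalized first stage, also under strong factors, and \cite{xu} develops the bootstrap. Two obstacles limit this theory. First, the fitted index has a mean squared error of order at least $1/T$. This error enters the bias of the slope and dominates $1/\sqrt{NT}$ when $N/T$ diverges. Second, weak factors cannot be estimated. Higher-order orthogonal moments \cite{bjw,bjnw} address the first obstacle, but start from consistent estimators of the nuisance parameters, which the second obstacle rules out. To our knowledge, no estimator was known to be $\sqrt{NT}$-consistent in the logit or probit model without a lower bound on the singular values, even for $N=T$.

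This paper removes both obstacles. We assume that $T\le N\le T^p$ for an arbitrary fixed $p$, that the errors are independent, that the regressors have idiosyncratic variation, and that the singular vectors of $\Gamma^l$ are not concentrated on a few rows or columns. We obtain the following.
\begin{enumerate}[\textup{(}1\textup{)}]
\item A single estimator of $\beta$ has risk of order $1/\sqrt{NT}$, uniformly over the singular values of $\Gamma^l$ (Theorem \ref{main}). Average partial effects are estimated at the same rate (Theorem \ref{ape}).
\item This estimator is asymptotically normal, with no bias and a feasible standard error, when $\sigma_r(\Gamma^l)/(NT)^{1/4}\to\infty$ and $\Gamma^d$ is negligible (Theorem \ref{main}). The rank is neither known nor estimated.
\item Neither the rate nor the order $(NT)^{1/4}$ can be improved (Theorem \ref{lower}).
\end{enumerate}

We do not try to recover the loadings and factors. We construct pseudo-outcomes whose mean is $\eta_{it}+O(1/\sqrt{NT})$, that is, a linear model. A Newton step for the equation $F(u)=Y_{it}$ has a bias which is quadratic in the error of its starting point. With several independent starting points, the step can be modified so that its bias is quadratic in their \emph{bias}, while their noise drops out. In the other direction, we show that in a linear model an entry can be predicted from other entries with a bias of order $(NT)^{-1/4}$, whatever the singular values. Alternating the two operations divides the bias by $\sqrt T$ at each round, until it reaches the square of $(NT)^{-1/4}$, which is the parametric rate.

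Several tools are borrowed. Debiasing a Taylor polynomial with independent estimators is a known device in functional estimation (see \cite{jh,kl,zlz}), and its symmetric version is the polar form of \cite{ramshaw}. Other periods serve as instruments in \cite{hnr,als}, and regression after a truncated singular value decomposition is used in \cite{ass}. Weights with a small operator norm come from \cite{awz}, and the projection on the column space of the regressors from \cite{higgins}. Our first stage is close to \cite{dpbw,mw}. The new elements are the iteration and a prediction bound which needs no gap in the spectrum (Lemma \ref{ridge}).

\section{Preliminaries}
The $k^{\rm th}$ largest singular value of a matrix $S$ is $\sigma_k(S)$. Its Frobenius, nuclear and operator norms are $|S|_2$, $|S|_*$ and $|S|_\op$, and $|S|_\infty=\max_{i,t}|S_{it}|$. The scalar product is $\ip{S}{S'}=\mathrm{tr}(S^\top S')$. The submatrix with rows in $I$ and columns in $A$ is $S_{IA}$, and $S_{It}$, $S_{iA}$ and $S_{\cdot A}$ have the obvious meaning. We write $\alpha\cdot X=\sum_k\alpha_kX_k$. Functions act entrywise, and so do the products and ratio in expressions such as $g'(\eta)E/F'(\eta)$. All projectors are orthogonal.

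The researcher chooses positive integers $R$ and $p$ and a number $M\ge2$. They bound respectively the rank, $\log N/\log T$, and the constants in Section \ref{sec:ass}. The \emph{leading projector} of $S$ projects onto the span of its first $\min(R,\rank(S))$ left singular vectors. Ties are broken by a fixed measurable rule.

We write $a\lesssim a'$ if $a\le Ca'$, where $C$ depends only on $F,K,R,M,p$. For a random variable $x$ and a number $a\ge0$, we write $x\prec a$, or $x=O_\prec(a)$, if
$$\left(\E|x|^q\right)^{1/q}\le C_q\,a\qquad\text{for all }q\ge1,$$
where $C_q$ depends only on $q,F,K,R,M,p$. No logarithmic factor is hidden in this notation. Limits are taken along sequences of models with $T\to\infty$.

The procedure uses sample splitting. Set
$$m=2p+4,\qquad L=p+1,\qquad J=(m+1)^{L+1}+1.$$
Assign every row to one of $J$ row folds and every column to one of $J$ column folds, uniformly, independently, and independently of the data. A \emph{cell} is the product of a row fold and a column fold.

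The estimator averages $J^2$ \emph{runs}, one for each cell. Fix a cell $I_\circ\times A_\circ$, called the target of the run. By a fixed rule, select a column fold $A_*\ne A_\circ$ and distinct row folds $I_*$ and $I_{\ell j}$, for $0\le\ell\le L$ and $0\le j\le m$, all different from $I_\circ$. Place the column folds other than $A_*$ at the leaves of a complete $(m+1)$-ary tree. A \emph{block of level $\ell$} is the union of the $(m+1)^\ell$ folds below a node of height $\ell$. For $\ell\le L$, a block $A$ of level $\ell$ has $m$ siblings $A_1,\dots,A_m$, whose indices are read modulo $m$. A row is \emph{active at level $\ell$} if it belongs to $I_\circ$ or to some $I_{\ell'j}$ with $\ell'\ge\ell$.

\section{First-stage estimator}
The first stage gives a rough estimator of each $\eta_{it}$ from the rows $I_*$ and the columns $A_*$. It uses the loss $\mathcal L(y,u)=\int_0^uF(s)\,ds-yu$, which is convex in $u$.
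\begin{enumerate}[\textup{(}a\textup{)}]
\item $(\wt\beta,\wt\Theta)$ minimizes $\sum_{i\in I_*,t\in A_*}\mathcal L\left(Y_{it},(\alpha\cdot X)_{it}+\Theta_{it}\right)$ over $|\alpha|_\infty\le M$, $|\Theta|_\infty\le M$ and $|\Theta|_*\le M\sqrt{RNT}$.
\item For $i\notin I_*$, $\wt v_i$ minimizes $\sum_{t\in A_*}\mathcal L\big(Y_{it},(\wt\beta\cdot X)_{it}+(v^\top\wt\Theta)_t\big)$ over $|v|_2^2\le 2JM/N$.
\item For $t\notin A_*$, $\wt w_t$ minimizes $\sum_{i\in I_*}\mathcal L\big(Y_{it},(\wt\beta\cdot X)_{it}+(\wt\Theta w)_i\big)$ over $|w|_2^2\le 2JM/T$.
\end{enumerate}
For $i\notin I_*$ and $t\notin A_*$, we set $\wt\eta_{it}=(\wt\beta\cdot X)_{it}+\wt v_i^\top\wt\Theta\wt w_t$.

\section{Second-stage estimator}
\subsection{The Newton step}
Let
$$\phi_y(u)=u+\frac{y-F(u)}{F'(u)}.$$
For a smooth function $\phi$, define
\begin{equation}\label{polar}
\mathcal T[\phi](x;z_1,\dots,z_m)=\sum_{k=0}^m\frac{\phi^{(k)}(x)}{k!}\binom mk^{-1}\sum_{\substack{\mathcal J\subset\{1,\dots,m\}\\|\mathcal J|=k}}\ \prod_{j\in\mathcal J}(z_j-x).
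\end{equation}
When all $z_j$ are equal, this is the Taylor polynomial of $\phi$ at $x$. It is affine in each $z_j$, so independent centered errors in the $z_j$ do not affect its mean. The initial pseudo-outcomes are $Z^0_{it}=\phi_{Y_{it}}(\wt\eta_{it})$.

\subsection{Updating the slope}\label{sec:psi}
For a cell $c$ and $k\le K$, let $Q_k^c$ minimize $|Q|_2^2+T|Q|_\op^2$ over the matrices supported on $c$ such that $\ip{Q}{X_k}=1$ and $\ip{Q}{X_{k'}}=0$ for $k'\ne k$. Set $Q_k=J^{-2}\sum_cQ_k^c$.

Suppose that pseudo-outcomes $Z^\ell$ are available on a row fold $I$. Let $A$ be the block of level $\ell$ which contains $A_\circ$, and take $\alpha\in\R^K$ and $W\in\R^{A_1\times A}$. Set $S=Z^\ell-\alpha\cdot X$ and let $Q$ be $Q_k^{I\times A_\circ}$, viewed as an $I\times A$ matrix. Let $P$ project onto the column space of $Q$, and let $\wh P$ be the leading projector of $PS_{IA_2}$. We define
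\begin{equation}\label{psi}
\psi^\ell_k(I,\alpha,W)=\alpha_k+\ip{Q-\wh PQ}{S_{IA}-S_{IA_1}W}.
\end{equation}

\subsection{The iteration}
Let
$$\epsilon_\ell=\max\left(T^{-(\ell+1)/2},(NT)^{-1/2}\right),\qquad\tau_\ell=\sqrt{NT}\epsilon_\ell+\sqrt T.$$
Start from $\wh\beta^{(-1)}=\wt\beta$ and repeat the following for $\ell=0,\dots,L$.
\begin{enumerate}[\textup{(}1\textup{)}]
\item Set $\wh\beta^{(\ell)}=\psi^\ell(I_{\ell0},\wh\beta^{(\ell-1)},0)$ and $S=Z^\ell-\wh\beta^{(\ell)}\cdot X$.
\item For each block $A$ of level $\ell$ and $j=1,\dots,m$, write $I=I_{\ell j}$ and $(B,B',B'')=(A_j,A_{j+1},A_{j+2})$. Let $P$ project onto the column space of $S_{IB'}$, and let $\wh P$ be the leading projector of $PS_{IB''}$. Let $W^j\in\R^{B\times A}$ minimize
$$\big|\wh P\left(S_{IA}-S_{IB}W\right)\big|_2^2+\tau_\ell^2|W|_2^2,$$
and denote its columns by $W^j_t$.
\item If $\ell<L$, for each block $A$ of level $\ell$, each $t\in A$ and each row $i$ active at level $\ell+1$, set
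$$G^j_{it}=\big(\wh\beta^{(\ell)}\cdot X\big)_{it}+S_{iA_j}W^j_t,\qquad Z^{\ell+1}_{it}=\mathcal T[\phi_{Y_{it}}]\left(\wt\eta_{it};G^1_{it},\dots,G^m_{it}\right).$$
\end{enumerate}
Step (2) is a ridge regression of the columns $A$ on the columns $B$, with instruments built from $B'$ and $B''$. Step (3) applies it to other rows, which gives $m$ conditionally independent predictions of $\eta_{it}$.

The output of the run is $\psi^L(I_\circ,\wh\beta^{(L)},W^1)$, where $W^1$ comes from the last round and corresponds to the block containing $A_\circ$. The estimator $\wh\beta$ is the average of the $J^2$ outputs, with coordinates truncated at $\pm(M+1)$. Its standard error is given by
$$\wh s_k^{\,2}=\sum_{i,t}Q_{kit}^2\frac{(Y_{it}-F(\wt\eta_{it}))^2}{F'(\wt\eta_{it})^2},$$
where $\wt\eta_{it}$ is taken from the run whose target contains $(i,t)$. If some $Q^c_k$ does not exist, we set $\wh\beta=0$ and $\wh s_k=1$.

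\section{Results}
\subsection{Restrictions on $E$, $\Gamma^l$, $\Gamma^d$ and $X$}\label{sec:ass}
The next three assumptions are maintained until the end of Section \ref{sec:ape}.
\begin{assumption}\label{aE}
We have $T\le N\le T^p$ and $|\beta|_\infty\le M$. The link is infinitely differentiable on $\R$ and $F'>0$. The errors are independent and centered, and $\E\exp(|E_{it}|/M)\le2$.
\end{assumption}
The errors can be heteroskedastic in an arbitrary way. Write the singular value decomposition of $\Gamma^l$ as $\Lambda\Sigma\Phi^\top$, where $\Lambda$ and $\Phi$ have $r$ orthonormal columns. Their rows are $\Lambda_i$ and $\Phi_t$, and $\Lambda_I$, $\Phi_A$ collect the rows in $I$ and $A$. Define
$$d=\max\left(\sqrt N|\Gamma^d|_\infty,\frac{|\Gamma^d|_*}{\sqrt T}\right),\qquad\theta=\min\left(1,\frac{(NT)^{1/4}}{\sigma_r(\Gamma^l)}\right),$$
with $\theta=0$ if $\Gamma^l=0$.
\begin{assumption}\label{aG}
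We have $r\le R$, $|\Gamma^l|_\infty\le M$, $\max_i|\Lambda_i|_2^2\le M/N$, $\max_t|\Phi_t|_2^2\le M/T$, and $d\le M$.
\end{assumption}
There is no lower bound on the singular values. For a suitable $M$, the conditions on $\Gamma^l$ hold when $\Gamma^l_{it}=\sum_{k\le R}\nu_k\lambda_{ik}f_{tk}$, the loadings and factors are bounded, their empirical second moment matrices have eigenvalues bounded away from zero, and $\nu_1,\dots,\nu_R\in[0,1]$ depend on $N$ and $T$ in any way. Strong factors correspond to $\nu_k=1$.
\begin{assumption}\label{aX}
For all $k$, $X_k=\Pi_k+U_k$, where $|X_k|_\infty\le M$, $|U_k|_\infty\le M$, $|U_k|_\op\le M\sqrt N$ and $|\Pi_k|_*\le M\sqrt NT^{3/4}$. The smallest eigenvalue of $(\ip{U_k}{U_{k'}})_{k,k'}$ is at least $NT/M$.
\end{assumption}
Similar decompositions are used in \cite{bg,awz}. For a suitable $M$, the assumption holds with probability approaching one if, given latent variables, the vectors $X_{it}=(X_{1it},\dots,X_{Kit})$ are bounded and independent, have covariance matrices bounded below, and have means $\Pi_k$ of rank at most $\sqrt T$. The matrices $\Pi_k$ can be related to $\Gamma^l$ in any way.

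Let $\mathcal E$ be the event on which, for every row fold $I$ and column fold $A$, the smallest eigenvalues of $\Lambda_I^\top\Lambda_I$ and $\Phi_A^\top\Phi_A$ are at least $1/(2J)$, and that of $(\ip{(U_k)_{IA}}{(U_{k'})_{IA}})_{k,k'}$ is at least $NT/(2MJ^2)$. It depends only on the folds.
\begin{proposition}\label{folds}
There are constants $C$ and $T_0$, depending only on $K,R,M,p$, such that $\Pro(\mathcal E)\ge1-Ce^{-T/C}$ and, on $\mathcal E$ and for $T\ge T_0$, all $Q^c_k$ exist and satisfy
\begin{equation}\label{Qb}
|Q_k^c|_\op\lesssim\frac1{T\sqrt N},\qquad|Q_k^c|_2\lesssim\frac1{\sqrt{NT}}.
\end{equation}
\end{proposition}
From now on, statements involving $\prec$ hold for $T\ge T_0$, conditionally on the folds and uniformly over their realizations in $\mathcal E$. They are also uniform in $(i,t)$.

\subsection{Reduction to a linear model}
\begin{proposition}\label{first}
For $i\notin I_*$ and $t\notin A_*$, we have $|\wt\eta_{it}|\lesssim1$ and $\wt\eta_{it}-\eta_{it}\prec T^{-1/4}$.
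\end{proposition}
The second stage can target any smooth function of the index. Let $g=(g_{it})$ be smooth functions whose derivatives of each order, including order zero, are bounded on compact sets uniformly in $i,t,N,T$. Constants may now depend on these bounds. Let $Z^g$ be defined like $Z^L$, except that in the last application of step (3) we replace $\phi_y$ by
$$\phi^g_y(u)=g_{it}(u)+g_{it}'(u)\frac{y-F(u)}{F'(u)}.$$
If $g$ is the identity, then $Z^g=Z^L$.
\begin{proposition}\label{lin}
On the target cell, $|\E[Z^g_{it}]-g_{it}(\eta_{it})|\lesssim1/\sqrt{NT}$, where the mean is conditional on the folds. For every nonrandom $Q$ supported on the target cell with $|Q|_2\lesssim1/\sqrt{NT}$,
$$\ip{Q}{Z^g-g(\eta)}=\ip{Q}{\frac{g'(\eta)E}{F'(\eta)}}+O_\prec\left(\frac{\theta+d+T^{-1/4}}{\sqrt{NT}}\right).$$
\end{proposition}

\subsection{Rate of convergence and asymptotic normality}
\begin{theorem}\label{main}
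Under Assumptions \ref{aE}--\ref{aX}, the following hold for $k=1,\dots,K$.
\begin{enumerate}[\textup{(}i\textup{)}]
\item We have the expansion
$$\wh\beta_k-\beta_k=\ip{Q_k}{\frac{E}{F'(\eta)}}+O_\prec\left(\frac{\theta+d+T^{-1/4}}{\sqrt{NT}}\right).$$
\item For every $q\ge1$, there is $C_q$ depending only on $q,F,K,R,M,p$ such that, for all $N$ and $T$ and unconditionally on the folds,
$$\left(\E|\wh\beta_k-\beta_k|^q\right)^{1/q}\le\frac{C_q}{\sqrt{NT}}.$$
\item Along any sequence such that $\theta\to0$, $d\to0$ and $\min_{i,t}\E[E_{it}^2]\ge1/M$,
$$\frac{\wh\beta_k-\beta_k}{\wh s_k}\xrightarrow{d}\mathcal N(0,1),$$
and $\sqrt{NT}\,\wh s_k$ is bounded and bounded away from zero in probability.
\end{enumerate}
\end{theorem}
Part (ii) involves no condition on the singular values. By Chebyshev's inequality, it implies that there are confidence intervals of length $O(1/\sqrt{NT})$ which are valid uniformly over the strength of the factors.

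Part (iii) goes beyond \cite{cfw,zz} in terms of the allowed dimensions even for strong factors, since $N$ can be any power of $T$. It also covers factors which are far from strong. When $N/T\to\infty$, $\sigma_r(\Gamma^l)$ can be negligible relative to $\sqrt N$, the usual order of $|E|_\op$. Components of $\Gamma^l$ whose singular values are $o(\sqrt T)$ can be moved to $\Gamma^d$, where they contribute $o(1)$ to $d$. So (iii) applies when each singular value is either $o(\sqrt T)$ or of larger order than $(NT)^{1/4}$. When $N$ and $T$ are proportional, the only order left out is $\sqrt T$.

\subsection{Average partial effects}\label{sec:ape}
Let $g(x,\alpha,u)$ be infinitely differentiable on $\R^K\times\R^K\times\R$, and
$$\mu=\frac1{NT}\sum_{i,t}g(X_{it},\beta,\eta_{it}).$$
The choice $g=\alpha_kF'(u)$ gives the average partial effect of a continuous regressor in the sample. The choice $g=F(u+(1-x_k)\alpha_k)-F(u-x_k\alpha_k)$ gives that of a binary regressor. Let $\wh\mu(\alpha)$ be the average over all $(i,t)$ of the pseudo-outcomes $Z^g_{it}$ for the functions $g(X_{it},\alpha,\cdot)$, each taken from the run whose target contains $(i,t)$. Set $\wh\mu=\wh\mu(\wh\beta)$.
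\begin{theorem}\label{ape}
Let $\overline g_k=(NT)^{-1}\sum_{i,t}\partial_{\alpha_k}g(X_{it},\beta,\eta_{it})$, and let $Q_\mu$ have entries $\partial_ug(X_{it},\beta,\eta_{it})/(NT)+\sum_k\overline g_kQ_{kit}$. Under Assumptions \ref{aE}--\ref{aX},
$$\wh\mu-\mu=\ip{Q_\mu}{\frac E{F'(\eta)}}+O_\prec\left(\frac{\theta+d+T^{-1/4}}{\sqrt{NT}}\right).$$
In particular, $\wh\mu-\mu\prec1/\sqrt{NT}$ whatever the strength of the factors.
\end{theorem}

\subsection{Lower bounds}
\begin{theorem}\label{lower}
Let $K=1$, let the outcomes be binary and independent, and let $F$ be the logistic or the standard normal distribution function. Let $X_1$ have entries in $\{-1,1\}$ and $\Gamma^d=0$. Let $\check\beta$ be any estimator.
\begin{enumerate}[\textup{(}i\textup{)}]
\item With $\Gamma^l=0$, we have $\sup_{\beta\in[0,2]}\E(\check\beta-\beta)^2\ge c/(NT)$, where $c>0$ depends only on $F$.
\item Suppose that $\sqrt{NT}(\check\beta-1)\xrightarrow d\mathcal N(0,v)$, with $v>0$, when $\beta=1$ and $\Gamma^l=0$. For every small enough $s>0$, there is a sequence of parameters with $\beta\to1$ and
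$$\Gamma^l=s(NT)^{-1/4}\lambda f^\top,\qquad\lambda\in\{-1,1\}^N,\quad f\in\{-1,1\}^T,$$
along which $\liminf\Pro(\check\beta\le\beta)>1/2$.
\end{enumerate}
\end{theorem}
The matrices in (ii) satisfy Assumption \ref{aG} and $\sigma_1(\Gamma^l)=s(NT)^{1/4}$. Along this sequence, no choice of standard error makes the $t$-statistic asymptotically standard normal. So the order $(NT)^{1/4}$ in Theorem \ref{main} (iii) cannot be lowered, for this or any other estimator. In the proof, $\lambda$ and $f$ are drawn independently of $X_1$, which can be a matrix of random signs. In a linear model, such a factor would be harmless. Here it attenuates the slope by an amount comparable to the standard error, and it cannot be detected.

\subsection{Scope}
The results are for static models with independent errors and a bounded index. They do not cover lagged outcomes, which \cite{zz} allows under strong factors. Assumption \ref{aG} excludes factors which load on a vanishing share of the units, and Assumption \ref{aX} excludes regressors without idiosyncratic variation. We do not claim that the asymptotic variance is efficient. Finally, the number of folds is large, since $J=344$ already for $p=1$, and the constants have not been optimized. The theorems establish what can be achieved with convex programs and linear algebra. They do not show that this implementation performs well in panels of moderate size.

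\section*{Appendix}
By the H\"older and Minkowski inequalities, bounds of the form $x\prec a$ can be multiplied and added. If $x_s\prec a_s$ uniformly in $s$, then $(\sum_sx_s^2)^{1/2}\prec(\sum_sa_s^2)^{1/2}$. Since $NT\le T^{p+1}$, using moments of order at least $8(p+1)$ shows that the maximum of at most $NT$ variables which are uniformly $O_\prec(a)$ is $O_\prec(T^{1/8}a)$. The letter $\kappa$ denotes a nonnegative random variable with $\kappa\prec1$, which can change from line to line.

We use three published inequalities. In the first two, the $x_s$ are independent centered random vectors, $q\ge2$, and $\|x\|_q=(\E|x|^q)^{1/q}$.
\begin{enumerate}[(I1)]
\item In a Euclidean space, $\|\sum_sx_s\|_q\le C_q\|(\sum_s|x_s|^2)^{1/2}\|_q$ (Marcinkiewicz--Zygmund; see Lemma 6.3 and Theorem 4.7 in \cite{lt}).
\item In a normed space, $\|\sum_sx_s\|_q\le C_q(\|\sum_sx_s\|_1+\|\max_s|x_s|\,\|_q)$ (Hoffmann-J\o rgensen; see Theorem 6.20 in \cite{lt}).
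\item Let $V$ have $n$ columns and independent centered entries with $\E|V_{it}|^{9/2}\le1$. If $O$ is nonrandom, has $s$ rows, and $|O|_\op\le1$, then $\E|OV|_\op\le C(\sqrt s+\sqrt n)$ (Theorem 1.1 in \cite{vershynin}).
\end{enumerate}
Let $V$ have at most $N$ rows and $T$ columns, and entries satisfying the conditions on the errors in Assumption \ref{aE}. Let $P$ be a nonrandom projector of rank at most $s$. Apply (I3) to an orthonormal basis of its range, then (I2) to the sum over the entries of $V$. Since $|V|_\infty\prec T^{1/8}$, we obtain
\begin{equation}\label{opb}
|PV|_\op\prec\sqrt{s+T}.
\end{equation}

\subsection*{Proof of Proposition \ref{folds}}
The matrices $\Lambda_I^\top\Lambda_I$ and $\Phi_A^\top\Phi_A$ have mean $\Id/J$. The matrix with entries $\ip{(U_k)_{IA}}{(U_{k'})_{IA}}/(NT)$ has a mean whose smallest eigenvalue is at least $1/(MJ^2)$. Changing the fold of one row changes any entry of these matrices by $O(1/N)$, and changing the fold of one column changes it by $O(1/T)$. The bounded differences inequality and a union bound give the first claim.

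Let $U^c_k$ equal $U_k$ on the cell $c$ and zero elsewhere, and let $\Omega_{kk'}=\ip{U_k^c}{X_{k'}}$. We have $|\ip{U_k^c}{\Pi_{k'}}|\le|U_k|_\op|\Pi_{k'}|_*\le M^2NT^{3/4}$. Hence, on $\mathcal E$ and for $T\ge T_0$, $|\Omega^{-1}|_\op\lesssim1/(NT)$. The matrix $Q=\sum_{k'}(\Omega^{-1})_{kk'}U^c_{k'}$ satisfies the constraints, and $|Q|_2^2\le T|Q|_\op^2\lesssim1/(NT)$. This bounds the minimum and gives \eqref{Qb}.\hfill$\Box$

\medskip
From now on the folds are fixed in $\mathcal E$. For a union $B$ of column folds and any $t$, the vector $w_t^*=\Phi_B(\Phi_B^\top\Phi_B)^{-1}\Phi_t^\top$ satisfies
\begin{equation}\label{wstar}
\Phi_B^\top w_t^*=\Phi_t^\top,\qquad\Gamma^l_{\cdot B}w_t^*=\Gamma^l_{\cdot t},\qquad|w_t^*|_2^2\le2JM/T.
\end{equation}
Similarly, for any $i$ there is $v_i^*$ such that $v_i^{*\top}\Gamma^l_{I_*\cdot}=\Gamma^l_{i\cdot}$ and $|v_i^*|_2^2\le2JM/N$.

\subsection*{Proof of Proposition \ref{first}}
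By the constraints and the Cauchy--Schwarz inequality, $\wt\eta_{it}$ and all the indices at which the losses in (a)--(c) are evaluated are bounded by a constant. We have
$$\mathcal L(Y_{it},u)-\mathcal L(Y_{it},\eta_{it})=\int_{\eta_{it}}^u(F(s)-F(\eta_{it}))\,ds-E_{it}(u-\eta_{it}),$$
and $F'$ is bounded above and away from zero on compact sets. So in each program, the fitted indices $\wh u$ and any feasible indices $u^*$ satisfy, on the entries involved,
\begin{equation}\label{basic}
|\wh u-\eta|_2^2\lesssim|u^*-\eta|_2^2+|\ip{E}{\wh u-u^*}|.
\end{equation}

In (a), write $\Theta^*=\Gamma^l_{I_*A_*}$ and take $u^*=\beta\cdot X+\Theta^*$, which is feasible. Then $|u^*-\eta|_2^2\lesssim T$. By trace duality, (I1) and \eqref{opb}, the last term of \eqref{basic} is at most
$$2M\sum_k|\ip{E_{I_*A_*}}{(X_k)_{I_*A_*}}|+2M\sqrt{RNT}\,|E|_\op\prec N\sqrt T.$$
Hence $|\wh u-u^*|_2\prec\sqrt NT^{1/4}$. With $Q=Q_k^{I_*\times A_*}$, \eqref{Qb} and trace duality yield
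$$\wt\beta_k-\beta_k=\ip{Q}{\wh u-u^*}-\ip{Q}{\wt\Theta-\Theta^*}\prec T^{-1/4}+T^{-1/2}.$$
It follows that $|\wt\Theta-\Theta^*|_2\prec\sqrt NT^{1/4}$.

In (b), take $v=v_i^*$. The previous bounds give $|u^*-\eta|_2\prec T^{1/4}$. The last term of \eqref{basic} is at most a constant times $N^{-1/2}|\wt\Theta E_{iA_*}^\top|_2$. This is $O_\prec(\sqrt T)$ by (I1), because $\wt\Theta$ is independent of $E_{iA_*}$ and $|\wt\Theta|_2\le M\sqrt{NT}$. Thus $|\wt v_i^\top\wt\Theta-\Gamma^l_{iA_*}|_2\prec T^{1/4}$.

In (c), take $w=w_t^*$ for $B=A_*$. The two terms on the right of \eqref{basic} are $O_\prec(N/\sqrt T)$ and $O_\prec(\sqrt N)$. Thus $|\wt\Theta\wt w_t-\Gamma^l_{I_*t}|_2\prec\sqrt NT^{-1/4}$. Finally, by \eqref{wstar},
$$\wt v_i^\top\wt\Theta\wt w_t-\Gamma^l_{it}=\wt v_i^\top\big(\wt\Theta\wt w_t-\Gamma^l_{I_*t}\big)+\wt v_i^\top\big(\Theta^*-\wt\Theta\big)w_t^*+\big(\wt v_i^\top\wt\Theta-\Gamma^l_{iA_*}\big)w_t^*.$$
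Each term is $O_\prec(T^{-1/4})$, as are $((\wt\beta-\beta)\cdot X)_{it}$ and $\Gamma^d_{it}$.\hfill$\Box$

\subsection*{Proof of Proposition \ref{lin}}
Fix a run. Let $\mathcal F_\ell$ be generated by the outcomes in the columns $A_*$ and in the rows which are not active at level $\ell$. A random element is \emph{free of} a set of entries if it is a function of the outcomes outside this set.

We say that $Z$ has property $(\mathrm P_\ell)$ for $g$ if, for all rows $i$ active at level $\ell$ and all $t\notin A_*$,
$$Z_{it}=g_{it}(\eta_{it})+b_{it}+\xi_{it},\qquad\xi_{it}=H_{it}E_{it}+\zeta_{it},$$
where the following hold.
\begin{enumerate}[\textup{(}i\textup{)}]
\item $b_{it}$ is $\mathcal F_\ell$-measurable and $b_{it}\prec\epsilon_\ell$.
\item If $A$ is the block of level $\ell$ containing $t$, then $H_{it}$ and $\zeta_{it}$ are measurable with respect to $\mathcal F_\ell$ and $Y_{iA}$. Moreover, $H_{it}$ does not depend on the outcomes of row $i$ in the fold of $t$.
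\item $\E[\zeta_{it}|\mathcal F_\ell]=0$, $\zeta_{it}\prec1/T$, and $H_{it}-g'_{it}(\eta_{it})/F'(\eta_{it})\prec T^{-1/4}$.
\end{enumerate}
When $g$ is not mentioned, it is the identity. We shall prove by induction that $Z^\ell$ has property $(\mathrm P_\ell)$ and that $|\wh\beta^{(\ell)}-\beta|_2\prec\epsilon_\ell$. The first lemma says that $\xi$ behaves like a matrix of independent errors.

\begin{lemma}\label{noise}
Let $Z$ have property $(\mathrm P_\ell)$ for $g$. Let $I$ be a set of rows active at level $\ell$, and $A$ a block of level $\ell$. Let the matrix $Q$ and the projector $P$, of rank at most $s$, be free of $I\times A$. Then
$$|\ip{Q}{\xi_{IA}}|\le\kappa|Q|_2,\qquad|P\xi_{IA}|_\op\prec\sqrt{s+T}.$$
If $Q$ is nonrandom, then $\ip{Q}{(\xi-g'(\eta)E/F'(\eta))_{IA}}\prec T^{-1/4}|Q|_2$.
\end{lemma}
\begin{proof}
We can assume that $|Q|_2\le1$. By (iii), $\max_{i,t}|H_{it}|\prec1$ and $\max_i|\zeta_{iA}|_2\prec T^{-3/8}$.

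Given the outcomes outside $I\times A$, the rows $\zeta_{iA}$, $i\in I$, are independent and centered. The sums $\ip{Q}{\zeta_{IA}}=\sum_iQ_{i\cdot}\zeta_{iA}^\top$ and $P\zeta_{IA}=\sum_iP_{\cdot i}\zeta_{iA}$ have square functions at most $\max_i|\zeta_{iA}|_2$ and $\sqrt s\max_i|\zeta_{iA}|_2$. So (I1) gives $\ip{Q}{\zeta_{IA}}\prec T^{-3/8}$ and $|P\zeta_{IA}|_2\prec\sqrt s$.

The block $A$ is the union of a bounded number of folds $A'$. Given the outcomes outside $I\times A'$, the matrices $Q$, $P$ and $H_{IA'}$ are fixed. By (I1) and \eqref{opb}, the contributions of $(H_{it}E_{it})_{i\in I,t\in A'}$ to $\ip{Q}{\xi_{IA}}$ and $|P\xi_{IA}|_\op$ have conditional $L^q$ norms at most $C_q\max|H_{it}|$ and $C_q\sqrt{s+T}\max|H_{it}|$. This proves the first two claims. For the last one, apply (I1) in the same way with $H_{it}-g_{it}'(\eta_{it})/F'(\eta_{it})$ in place of $H_{it}$. The square function is $O_\prec(T^{-1/4})$ by Minkowski's inequality.
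\end{proof}

In the next three lemmas, $Z^\ell$ has property $(\mathrm P_\ell)$, $I$ is a row fold active at level $\ell$, and $\alpha$ is a random vector with $|\alpha-\beta|_2\prec\epsilon$ for some $\epsilon\ge\epsilon_\ell$. We set $\tau=\sqrt{NT}\epsilon+\sqrt T$ and write
\begin{equation}\label{dec}
S=Z^\ell-\alpha\cdot X=\Gamma^l+\Delta+\xi,\qquad\Delta=\Gamma^d+b+(\beta-\alpha)\cdot X,\qquad\Delta_{it}\prec\epsilon+\frac d{\sqrt N}.
\end{equation}

\begin{lemma}\label{proj}
Let $B$ be a block of level $\ell$, and let $P$ be a projector of rank at most $T$ which is free of $I\times B$. Let $\wh P$ be the leading projector of $PS_{IB}$. Then
$$|P(S-\Gamma^l)_{IB}|_\op\prec\tau,\qquad|(P-\wh P)\Lambda_I\Sigma|_\op\prec\tau.$$
\end{lemma}
\begin{proof}
Let $\nu=|P(S-\Gamma^l)_{IB}|_\op$. We have $\nu\le|\Delta_{IB}|_2+|P\xi_{IB}|_\op\prec\tau$ by \eqref{dec} and Lemma \ref{noise}. The range of $\wh P$ lies in that of $P$, and $\rank(P\Gamma^l_{IB})\le R$. By Weyl's inequality, $|(P-\wh P)S_{IB}|_\op=\sigma_{R+1}(PS_{IB})\le\nu$. Hence $|(P-\wh P)\Lambda_I\Sigma\Phi_B^\top|_\op\le2\nu$. We conclude because the smallest eigenvalue of $\Phi_B^\top\Phi_B$ is at least $1/(2J)$.
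\end{proof}

\begin{lemma}\label{slope}
Use the notation of Section \ref{sec:psi} and write $B=A_1$. Suppose that $\alpha$ and $W$ are free of the entries of the rows $I$ outside $A_*$. Suppose also that $|W|_2\prec1$ and $|\Phi_A^\top-\Phi_B^\top W|_2\prec\vartheta$ for some $\vartheta\le1$. Then
$$\psi_k^\ell(I,\alpha,W)-\beta_k-\ip{Q}{(Z^\ell-\eta)_{IA}}\prec\frac\epsilon{\sqrt T}+\frac{\vartheta+d+T^{-1/2}}{\sqrt{NT}}.$$
\end{lemma}
\begin{proof}
Let $\overline Q=Q-\wh PQ=(P-\wh P)Q$. The constraints on $Q$ give
$$\ip{Q}{(\Delta+\xi)_{IA}}=\beta_k-\alpha_k+\ip{Q}{(Z^\ell-\eta+\Gamma^d)_{IA}}.$$
By \eqref{psi}, the quantity to be bounded is therefore
$$\ip{Q}{\Gamma^d_{IA}}-\ip{\wh PQ}{(\Delta+\xi)_{IA}}-\ip{\overline QW^\top}{(\Delta+\xi)_{IB}}+\ip{Q}{(P-\wh P)\Lambda_I\Sigma(\Phi_A^\top-\Phi_B^\top W)}.$$
The first term is at most $|Q|_\op d\sqrt T$ in absolute value. Next, $|\wh PQ|_2\le\sqrt R|Q|_\op$ and $|\overline QW^\top|_2\le|Q|_\op|W|_2$. Both matrices are free of $I\times(A\cup B)$, because $\wh P$ is computed on $A_2$. By \eqref{dec} and Lemma \ref{noise}, the second and third terms are $O_\prec(|Q|_\op(\sqrt{NT}\epsilon+d\sqrt T+1))$. In the last term, the second matrix has rank at most $R$, so its nuclear norm is $O_\prec(\tau\vartheta)$ by Lemma \ref{proj}. We conclude by trace duality and \eqref{Qb}.
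\end{proof}

The next lemma analyzes step (2). We set $\rho=\sqrt{\epsilon_{\ell+1}}$. Because $T\le N\le T^p$, we have
\begin{equation}\label{rates}
\epsilon_\ell\le T^{-1/2},\qquad\frac{\epsilon_\ell}{\sqrt T}\le\rho^2,\qquad\frac1N\le\frac1{\sqrt{NT}}\le\rho^2\le\frac1T,
\end{equation}
and $\epsilon_\ell=\rho^2=1/\sqrt{NT}$ when $\ell\ge p$.

\begin{lemma}\label{ridge}
Suppose that $|\wh\beta^{(\ell)}-\beta|_2\prec\epsilon_\ell$. Let $I,A,B$ and $W=W^j$ be as in step (2). For all $i\le N$ and $t\in A$,
$$|W_t|_2\prec T^{-1/2},\qquad\Gamma^l_{iB}W_t-\Gamma^l_{it}\prec\rho.$$
If $\ell\ge p$, then $|\Phi_A^\top-\Phi_B^\top W|_2\prec\theta$, and there are vectors $a_i\in\R^I$, free of $I\times A$, such that $|a_i|_2\prec\rho$ and
$$\Gamma^l_{iB}W_t-\Gamma^l_{it}=a_i^\top\xi_{It}+O_\prec\big(\rho(\theta+d+T^{-1/2})\big).$$
\end{lemma}
\begin{proof}
We use \eqref{dec} with $\alpha=\wh\beta^{(\ell)}$, $\epsilon=\epsilon_\ell$ and $\tau=\tau_\ell$. The vector $\wh\beta^{(\ell)}$ is computed from $\mathcal F_\ell$ and the rows $I_{\ell0}$. So, by (ii), $P$ is free of $I\times(A\cup B\cup B'')$ and $\wh P$ is free of $I\times(A\cup B)$. Let $D=\wh PS_{IB}$ and consider on $\R^B$ the norm
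$$\|h\|^2=T\left(\tau^{-2}|Dh|_2^2+|h|_2^2\right).$$

\emph{Step 1.} We show that there is a single $\kappa$ such that
\begin{equation}\label{key}
|\Gamma^l_{\cdot B}h|_\infty\le\kappa\rho\|h\|\qquad\text{for all }h\in\R^B.
\end{equation}
Let $\gamma=\Gamma^l_{IB}h$ and $x=\tau\|h\|/\sqrt T$, so that $|Dh|_2\le x$ and $|h|_2\le x/\tau$. We have
$$P\gamma=Dh-\wh P(S-\Gamma^l)_{IB}h+(P-\wh P)\Lambda_I\Sigma\Phi_B^\top h.$$
Apply Lemma \ref{proj} to $(\wh P,B)$ for the second term and to $(P,B'')$ for the third. This gives $|P\gamma|_2\le\kappa x$.

We now pass from $P\gamma$ to $\gamma$. Let $v=\Phi_{B'}(\Phi_{B'}^\top\Phi_{B'})^{-1}\Phi_B^\top h$, so that $\Gamma^l_{IB'}v=\gamma$ and $|v|_2\lesssim x/\tau$. Let $V=(S-\Gamma^l)_{IB'}$, and let $P_\Lambda$ be the nonrandom projector onto the column space of $\Lambda_I$. The vector $\gamma+Vv=S_{IB'}v$ lies in the range of $P$, and $\gamma$ lies in that of $P_\Lambda$. Hence
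$$|\gamma|_2^2=\ip{\gamma+Vv}{P\gamma}-\ip{P_\Lambda Vv}{\gamma}.$$
By Lemmas \ref{noise} and \ref{proj}, $|V|_\op\prec\tau+\sqrt N$ and $|P_\Lambda V|_\op\prec\tau$. It follows that
$$|\gamma|_2^2\le\kappa x|\gamma|_2+\kappa\left(1+\frac{\sqrt N}\tau\right)x^2,\qquad\text{so}\qquad|\gamma|_2^2\le\kappa\left(1+\frac{\sqrt N}\tau\right)x^2.$$
By Assumption \ref{aG} and the definition of $\mathcal E$,
$$|\Gamma^l_{\cdot B}h|^2_\infty\le\frac MN|\Sigma\Phi_B^\top h|^2_2\le\frac{2JM}N|\gamma|^2_2\le\kappa\left(\frac{\tau^2}{NT}+\frac\tau{T\sqrt N}\right)\|h\|^2.$$
The term in parentheses is at most $2\epsilon_\ell^2+2/N+\epsilon_\ell/\sqrt T+1/\sqrt{NT}\le6\rho^2$ by \eqref{rates}. This proves \eqref{key}.

We always have $|\Phi_B^\top h|_2\le|h|_2\le\|h\|/\sqrt T$. Also, $\sigma_r(\Gamma^l)|\Phi_B^\top h|_2\le|\Gamma^l_{\cdot B}h|_2\le\kappa\sqrt N\rho\|h\|$. When $\ell\ge p$, we have $\sqrt N\rho=(NT)^{1/4}/\sqrt T$, and the two bounds give
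\begin{equation}\label{key2}
|\Phi_B^\top h|_2\le\kappa\theta\|h\|/\sqrt T\qquad\text{for all }h\in\R^B.
\end{equation}

\emph{Step 2.} Let $\Psi=(D^\top D+\tau^2\Id)^{-1}D^\top$. Then $W_t=\Psi S_{It}$, $\Psi=\Psi\wh P$, and $\|\Psi y\|\le\sqrt T|\wh Py|_2/\tau$ for all $y$. By \eqref{wstar}, $W_t-w_t^*=h_t+\Psi y_t$, where
$$h_t=-\tau^2(D^\top D+\tau^2\Id)^{-1}w_t^*,\qquad y_t=(\Delta+\xi)_{It}-(\Delta+\xi)_{IB}w_t^*.$$
The definitions of $h_t$ and $w_t^*$ yield
$$\|h_t\|^2=-T\ip{h_t}{w_t^*}\lesssim\sqrt T|\Phi_B^\top h_t|_2.$$
So $\|h_t\|\lesssim1$ in all cases, and $\|h_t\|\prec\theta$ when $\ell\ge p$, by \eqref{key2}.

The projector $\wh P$ has rank at most $R$ and is free of $I\times(A\cup B)$. Applying Lemma \ref{noise} to each vector of an orthonormal basis of its range gives $|\wh P\xi_{It}|_2\prec1$ and $|\wh P\xi_{IB}w_t^*|_2\prec T^{-1/2}$. With \eqref{dec}, we get
$$|\wh P(y_t-\xi_{It})|_2\prec\sqrt N\epsilon_\ell+d+T^{-1/2}.$$
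Since $\tau/\sqrt T=\sqrt N\epsilon_\ell+1$, we obtain $\|\Psi y_t\|\prec1$, hence $\|W_t-w_t^*\|\prec1$. With \eqref{wstar} and \eqref{key}, this proves the first two claims.

Let $\ell\ge p$. By \eqref{key2}, $|\Phi_B^\top W_t-\Phi_t^\top|_2\prec\theta/\sqrt T$, and summing the squares over $t\in A$ gives the third claim. Now $\sqrt N\epsilon_\ell=T^{-1/2}$, so $\|h_t+\Psi(y_t-\xi_{It})\|\prec\theta+d+T^{-1/2}$. The last claim follows from \eqref{key} with $a_i=(\Gamma^l_{iB}\Psi)^\top$. This vector is free of $I\times A$, and $|a_i^\top y|\le\kappa\rho\|\Psi y\|\le\kappa\rho|y|_2$ for all $y$.
\end{proof}

\begin{lemma}\label{newton}
Let $\ell<L$. Suppose that $Z^\ell$ has property $(\mathrm P_\ell)$ and $|\wh\beta^{(\ell)}-\beta|_2\prec\epsilon_\ell$. Then the output of step (3), computed with $\phi^g$, has property $(\mathrm P_{\ell+1})$ for $g$. If $\ell=p$, its component $b$ satisfies
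$$\ip{Q}{b}\prec\frac{\theta+d+T^{-1/2}}{\sqrt{NT}}$$
for every nonrandom $Q$ supported on the target cell with $|Q|_2\lesssim1/\sqrt{NT}$.
\end{lemma}
\begin{proof}
Let $i$ be active at level $\ell+1$, and let $t$ belong to the block $A$ of level $\ell$. Below, $\Delta$ and $\xi$ refer to level $\ell$. By \eqref{dec}, $G^j_{it}-\eta_{it}=e^j_{it}+n^j_{it}$, where $n^j_{it}=\xi_{iA_j}W^j_t$ and
\begin{equation}\label{ej}
e^j_{it}=\left(\Gamma^l_{iA_j}W^j_t-\Gamma^l_{it}\right)+\left(\Delta_{iA_j}W_t^j-\Gamma^d_{it}-\big((\beta-\wh\beta^{(\ell)})\cdot X\big)_{it}\right).
\end{equation}
The second bracket is $O_\prec(\epsilon_\ell+d/\sqrt N)$. By \eqref{rates} and Lemmas \ref{noise} and \ref{ridge}, $e^j_{it}\prec\rho\le T^{-1/2}$ and $n^j_{it}\prec T^{-1/2}$. The variables $e^j_{it}$ are $\mathcal F_{\ell+1}$-measurable. Given $\mathcal F_{\ell+1}$, the variable $n^j_{it}$ is a centered function of $Y_{iA_j}$. So $n^1_{it},\dots,n^m_{it}$ are conditionally independent.

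We drop the indices $(i,t)$ for a moment. We have $\phi^g_Y=\chi+Eg'/F'$, where the function $\chi=\phi^g_{F(\eta)}$ satisfies
$$\chi(\eta)=g(\eta),\qquad\chi'(\eta)=0.$$
Since $\mathcal T$ is linear, the new pseudo-outcome is $\mathcal T[\chi](\wt\eta;G)+HE$, with $H=\mathcal T[g'/F'](\wt\eta;G)$. By Proposition \ref{first}, $G^j-\wt\eta\prec T^{-1/4}$ and therefore $H-g'(\eta)/F'(\eta)\prec T^{-1/4}$.

Let $\pi$ be the Taylor polynomial of degree $m$ of $\chi$ at $\wt\eta$. A symmetric function of $z_1,\dots,z_m$ which is affine in each variable is a combination of elementary symmetric polynomials. It is thus determined by its values on the diagonal. Both $\mathcal T[\chi](\wt\eta;\cdot)$ and $\mathcal T[\pi](\eta;\cdot)$ equal $\pi$ on the diagonal, so they coincide. Hence
$$\mathcal T[\chi](\wt\eta;G)=g(\eta)+\sum_{\mathcal J\subset\{1,\dots,m\}}c_{\mathcal J}\prod_{j\in\mathcal J}(e^j+n^j),$$
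where $c_\emptyset=\pi(\eta)-g(\eta)$ and $c_{\mathcal J}=\pi^{(k)}(\eta)/\big(k!\binom mk\big)$ for $k=|\mathcal J|\ge1$. These coefficients are bounded and $\mathcal F_0$-measurable. For $|\mathcal J|\le1$, Taylor's theorem and the choice of $m$ give
$$|c_{\mathcal J}|\lesssim|\wt\eta-\eta|^m\prec T^{-m/4}\le\frac{T^{-1/2}}{\sqrt{NT}}.$$
Define the new components by
\begin{equation}\label{newb}
b=\sum_{\mathcal J}c_{\mathcal J}\prod_{j\in\mathcal J}e^j,\qquad\zeta=\mathcal T[\chi](\wt\eta;G)-g(\eta)-b.
\end{equation}
Then $b$ is $\mathcal F_{\ell+1}$-measurable and $b\prec\rho^2=\epsilon_{\ell+1}$. Every term of $\zeta$ contains at least one of the independent centered variables $n^j$, and contains each of them at most once. So $\E[\zeta|\mathcal F_{\ell+1}]=0$, and $\zeta\prec1/T$. Besides $\mathcal F_{\ell+1}$, $H$ and $\zeta$ involve only $Y_{iA_1},\dots,Y_{iA_m}$. These siblings lie in the parent of $A$ and do not meet the fold of $t$. This proves $(\mathrm P_{\ell+1})$.

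Let $\ell=p$, so that $\rho^2=1/\sqrt{NT}$, and let $A$ contain $A_\circ$. Because $\sum_{i,t}|Q_{it}|\lesssim1$, the terms of \eqref{newb} with $|\mathcal J|\ne2$ contribute $O_\prec(\rho^2T^{-1/2})$ to $\ip Qb$. Take $\mathcal J=\{j,j'\}$ and $I=I_{\ell j}$. By \eqref{ej}, \eqref{rates} and Lemma \ref{ridge},
$$e^j_{it}=a_i^\top\xi_{It}+O_\prec\big(\rho(\theta+d+T^{-1/2})\big).$$
So the contribution of $\mathcal J$ is
$$\ip{\wt Q}{\xi_{IA}}+O_\prec\big(\rho^2(\theta+d+T^{-1/2})\big),\qquad\wt Q_{\cdot t}=\sum_iQ_{it}\,c_{\mathcal J,it}\,e^{j'}_{it}\,a_i.$$
The variables $e^{j'}_{it}$ are computed from $\mathcal F_\ell$ and the rows $I_{\ell0}$ and $I_{\ell j'}$. Hence $\wt Q$ is free of $I\times A$. Moreover, $|\wt Q_{\cdot t}|_2\prec\rho^2\sqrt N|Q_{\cdot t}|_2$, so $|\wt Q|_2\prec\rho^2T^{-1/2}$. Lemma \ref{noise} completes the proof.
\end{proof}

We can now carry out the induction. The matrix $Z^0$ has property $(\mathrm P_0)$ with $H=1/F'(\wt\eta)$, $\zeta=0$ and $b=\phi_{F(\eta)}(\wt\eta)-\eta$. Indeed, $|b_{it}|\lesssim(\wt\eta_{it}-\eta_{it})^2\prec T^{-1/2}$. Also, $|\wh\beta^{(-1)}-\beta|_2\lesssim1=\epsilon_{-1}$.

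Suppose that $Z^\ell$ has property $(\mathrm P_\ell)$ and $|\wh\beta^{(\ell-1)}-\beta|_2\prec\epsilon_{\ell-1}$. Apply Lemma \ref{slope} with $I=I_{\ell0}$, $W=0$, $\vartheta=1$ and $\epsilon=\epsilon_{\ell-1}$. By \eqref{Qb} and Lemma \ref{noise}, $\ip{Q}{(Z^\ell-\eta)_{IA}}\prec\epsilon_\ell$. Since $\epsilon_{\ell-1}/\sqrt T\le\epsilon_\ell$, we obtain $|\wh\beta^{(\ell)}-\beta|_2\prec\epsilon_\ell$. If $\ell<L$, Lemma \ref{newton} then gives $(\mathrm P_{\ell+1})$. The two statements therefore hold for all $\ell\le L$.

Finally, apply Lemma \ref{newton} with $\ell=p=L-1$ and a general $g$. As $\xi$ is centered and $\epsilon_L=1/\sqrt{NT}$, we get the bound on the mean of $Z^g$. The expansion follows from the bound on $\ip Qb$ and the last claim of Lemma \ref{noise}.\hfill$\Box$

\subsection*{Proof of Theorem \ref{main}}
(i) Fix a run with target $c$. We have shown that $|\wh\beta^{(L)}-\beta|_2\prec1/\sqrt{NT}$. By Lemma \ref{ridge}, the matrix $W^1$ of the last round satisfies the conditions of Lemma \ref{slope} with $I=I_\circ$ and $\vartheta=\theta$. That lemma and Proposition \ref{lin} show that coordinate $k$ of the output is
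$$\beta_k+\ip{Q^c_k}{\frac E{F'(\eta)}}+O_\prec\left(\frac{\theta+d+T^{-1/4}}{\sqrt{NT}}\right).$$
Averaging over $c$ gives the expansion for the average $\overline\beta_k$ before truncation. By (I1), \eqref{Qb}, $\theta\le1$ and $d\le M$, we get $\overline\beta_k-\beta_k\prec1/\sqrt{NT}$. Truncation has no effect unless $|\overline\beta_k-\beta_k|>1$, and it changes the estimator by at most $|\overline\beta_k-\beta_k|^2\prec1/(NT)$.

(ii) On $\mathcal E$ and for $T\ge T_0$, the bound has just been proved. In all cases, $|\wh\beta_k-\beta_k|\le2M+1$. The complement of $\mathcal E$ has probability at most $Ce^{-T/C}$, which is less than a constant times any fixed negative power of $NT\le T^{p+1}$. If $T<T_0$, then $NT$ is bounded.

(iii) Let $s_k^2=\sum_{i,t}Q_{kit}^2\E[E_{it}^2]/F'(\eta_{it})^2$. We have $1=\ip{Q_k}{X_k}\le M\sqrt{NT}|Q_k|_2$. With \eqref{Qb}, this shows that $|Q_k|_2$ and $s_k$ are of exact order $1/\sqrt{NT}$. Also, $|Q_k|_\infty\le|Q_k|_\op\lesssim T^{-1/2}s_k$. So Lyapunov's condition holds, and $\ip{Q_k}{E/F'(\eta)}/s_k$ is asymptotically standard normal. By Proposition \ref{first} and (I1),
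$$\wh s_k^{\,2}-s_k^2=\sum_{i,t}Q_{kit}^2\frac{E_{it}^2-\E[E_{it}^2]}{F'(\eta_{it})^2}+O_\prec\big(T^{-1/4}s_k^2\big)\prec T^{-1/4}s_k^2.$$
The result follows from (i) and $\Pro(\mathcal E)\to1$.\hfill$\Box$

\subsection*{Proof of Theorem \ref{ape}}
Apply Proposition \ref{lin} in each run, with $Q$ equal to $1/(NT)$ on the target cell, and sum over the runs. This gives
$$\wh\mu(\beta)-\mu=\frac1{NT}\sum_{i,t}\partial_ug(X_{it},\beta,\eta_{it})\frac{E_{it}}{F'(\eta_{it})}+O_\prec\left(\frac{\theta+d+T^{-1/4}}{\sqrt{NT}}\right).$$
The pseudo-outcomes are linear in $g$, so $\partial_{\alpha_k}\wh\mu(\beta)$ is the same statistic for the function $\partial_{\alpha_k}g$. By the previous display and (I1), it equals $\overline g_k+O_\prec(1/\sqrt{NT})$. By \eqref{polar}, the second derivatives of $\wh\mu(\cdot)$ are bounded on $[-M-1,M+1]^K$ by a constant times
$$\frac1{NT}\sum_{i,t}(1+|Y_{it}|)\prod_{j=1}^m\big(1+|G^j_{it}|\big)\prec1.$$
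Hence $\wh\mu(\wh\beta)-\wh\mu(\beta)=\sum_k\overline g_k(\wh\beta_k-\beta_k)+O_\prec(1/(NT))$. We conclude by Theorem \ref{main} (i), (I1) and $|Q_\mu|_2\lesssim1/\sqrt{NT}$.\hfill$\Box$

\subsection*{Proof of Theorem \ref{lower}}
(i) With $\Gamma^l=0$, the Kullback--Leibler divergence between the models with $\beta=1$ and $\beta=1+1/\sqrt{NT}$ is bounded by a constant depending only on $F$. The claim follows from the two-point bound of Theorem 2.2 in \cite{tsybakov}.

(ii) Both links satisfy $F(-u)=1-F(u)$ and $F''(1)<0$. Let $a=s(NT)^{-1/4}$, and let $\beta_s\in[1-a,1+a]$ solve
$$F(\beta_s+a)+F(\beta_s-a)=2F(1).$$
Set $\delta=F(\beta_s+a)-F(1)$. Taylor expansions give $\delta/a\to F'(1)$ and
$$\sqrt{NT}(\beta_s-1)\to c_1s^2,\qquad c_1=-\frac{F''(1)}{2F'(1)}>0.$$
By the symmetry of $F$, when $\beta=\beta_s$ and $\Gamma^l=a\lambda f^\top$ we have
$$\Pro(Y_{it}=1)=F(X_{1it})+\delta\lambda_if_t.$$

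Let $\Pro_0$ be the law of $Y$ when $\beta=1$ and $\Gamma^l=0$. Let $\Pro_s$ be the mixture of the above laws when the coordinates of $\lambda$ and $f$ are independent uniform signs. Put $\omega=\delta^2/(F(1)F(-1))$. Then $NT\omega^2\to h=c_2s^4$, where $c_2>0$ depends only on $F$. We take $s$ small enough that $h\le1/2$.

With independent uniform signs $u_i$ and $v_t$, and $x=\mathrm{artanh}(\omega)$, the second moment of the likelihood ratio is
$$\E_0\left[\left(\frac{d\Pro_s}{d\Pro_0}\right)^2\right]=\E\prod_{i,t}(1+\omega u_iv_t)=(1-\omega^2)^{NT/2}\,\E\exp\Big(x\sum_iu_i\sum_tv_t\Big).$$
Let $z$ be an independent standard normal variable. Using $\cosh(y)\le e^{y^2/2}$ twice, the last expectation is at most
$$\E\exp\Big(\frac{x^2T}2\Big(\sum_iu_i\Big)^2\Big)=\E\exp\Big(x\sqrt Tz\sum_iu_i\Big)\le\E\exp\Big(\frac{x^2NTz^2}2\Big)=(1-x^2NT)^{-1/2}$$
for $T$ large. So the second moment has limit superior at most $e^{-h/2}(1-h)^{-1/2}\le1+h^2$. The total variation distance between $\Pro_0$ and $\Pro_s$ thus has limit superior at most $h/2$. Consequently,
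$$\liminf\Pro_s(\check\beta\le\beta_s)\ge\Pro\left(z\le\frac{c_1s^2}{\sqrt v}\right)-\frac{c_2s^4}2,$$
which exceeds $1/2$ for all small $s>0$. For each $N$ and $T$, some pair $(\lambda,f)$ gives a probability at least as large as the mixture.\hfill$\Box$

\end{document}
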